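# Uniqueness in law for polynomial diffusions without moment determinacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Filipović and Larsson proved existence of polynomial diffusions on a large class of semialgebraic state spaces, but uniqueness only under additional growth or structural assumptions. We show that their existence conditions always imply uniqueness. We also show that existence implies uniqueness for polynomial coefficients on every convex polyhedron, and for smooth coefficients on every manifold with corners. No ellipticity is assumed. These results follow from a new weak uniqueness theorem for multidimensional square-root equations. Answering a question of Filipović and Larsson, we also construct two mutually singular continuous processes with all the joint moments of geometric Brownian motion. Nevertheless, our uniqueness theorem implies that Markov cubature rules matching four moments converge, as do their American option prices.

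## 1. Introduction

Let $E\subset\mathbb R^d$ be closed, and let
$$\mathcal G=\tfrac12\operatorname{tr}(a\nabla^2)+b\cdot\nabla ,$$
where the symmetric matrix $a$ is positive semidefinite on $E$, but not necessarily elsewhere. A *solution* is a continuous $E$-valued process solving the local martingale problem for $\mathcal G$. We call $E$ *viable* if a solution exists from every point of $E$. If $\deg a\le2$ and $\deg b\le1$, solutions are called *polynomial diffusions*.

The moments of a polynomial diffusion are explicit. Filipović, Larsson and Pulido [FLP] use this to approximate the process by Markov chains that match its moments, and they leave convergence of these *Markov cubature rules* open. Behind that question lies a more basic one: does $\mathcal G$ determine the process?

### Previous results

Uniqueness is classical if $a$ is $C^2$ and positive semidefinite on all of $\mathbb R^d$ and $b$ is locally Lipschitz, because $a^{1/2}$ is then locally Lipschitz [PS, SV]. This excludes even $a(x)=x$ on $\mathbb R_+$.

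For polynomial diffusions, Filipović and Larsson [FL, Theorems 4.2–4.4] prove uniqueness in three cases:

- $a$ grows at most linearly on $E$, so that moments determine the law;
- $d=1$;
- the system is triangular, with a Lipschitz condition on the dependent block.

Their existence theorem [FL, Theorem 5.3] has none of these restrictions. For polynomial processes with jumps, uniqueness can fail [KK].

For more general coefficients, uniqueness is known on the orthant when $a=\operatorname{diag}(x_i\gamma_i(x))$ with $\gamma_i>0$ [ABBP, BP1], and on manifolds with corners for operators that are elliptic in square-root coordinates [EM]. Catalytic branching networks, in which $a$ is diagonal with entries such as $\gamma_i(x)x_ix_{i+1}$, are treated in [DP, BP2, K]; see [XX] for pathwise uniqueness in the cyclic case. The network theorems of [DP, BP2, K] require $\gamma_i>0$ and strictly positive drift on the faces of catalysts and reactants. They also exclude starting points where a reactant and all its catalysts vanish, a case raised in [BP2]. These works allow rougher coefficients than we do, but all depend on a nondegeneracy assumption.

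### New results

**Theorem 1.** *In each of the following cases, two solutions with the same initial law have the same law.*

**(a)** *The coefficients are polynomials of any degree, and*
$$E=\{x\in M: p(x)\ge0\ \ \forall p\in\mathcal P\},\qquad M=\{x:q(x)=0\ \ \forall q\in\mathcal Q\},$$
*for finite sets of polynomials $\mathcal P,\mathcal Q$ with the following properties. On $M$, the gradients $\nabla q$ are linearly independent, $a\nabla q=0$, $\mathcal Gq=0$, and $a\nabla p=p\,h_p$ with $h_p$ polynomial. Moreover $\mathcal Gp>0$ on $E\cap\{p=0\}$.*

**(b)** *The coefficients are polynomials of any degree, and $E$ is a viable convex polyhedron.*

**(c)** *$a\in C^4$, $b\in C^2$, and $E$ is a viable submanifold with corners. That is, in smooth local coordinates $E$ is $\mathbb R_+^l\times\mathbb R^k\times\{0\}$.*

The hypotheses of [FL, Theorem 5.3] imply (a). **Every polynomial diffusion constructed by that theorem is therefore unique in law.** In (b) and (c), the matrix $a$ may degenerate arbitrarily and the inward drift may vanish. In particular, (c) covers catalytic networks with smooth coefficients from every starting point.

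We deduce Theorem 1 from the following result. Square roots of vectors are taken componentwise.

**Theorem 2.** *Let $\sigma:\mathbb R_+^d\to\mathbb R^{d\times d}$ and $\lambda,g:\mathbb R_+^d\to\mathbb R^d$ be locally Lipschitz, with*
$$g_i(r)=\sigma_{ij}(r)=\sigma_{ji}(r)=0\quad\text{whenever } r_i=0\text{ and } j\ne i. \tag{1}$$
*Then uniqueness in law holds for $\mathbb R_+^d$-valued solutions of*
$$dX_i=\Big(\lambda_i(\sqrt X)^2+\sqrt{X_i}\,g_i(\sqrt X)\Big)dt+\sqrt{2X_i}\,\sum_k\sigma_{ik}(\sqrt X)\,dW_k .$$

The lognormal law is not determined by its moments. Filipović and Larsson [FL, Section 4] asked whether a different *process* can share all joint moments, at all times, with geometric Brownian motion. It can, so Theorem 1 is not a consequence of moment determinacy even on path space.

**Theorem 3.** *Let $Y_t=\exp(W_t+\mu t)$, $T>0$ and $t_n=T/\sqrt{n+1}$. The number*
$$\mathcal N=\#\{n\ge0:\ W_{t_n}-W_{t_{n+1}}>n(t_n-t_{n+1})\}$$
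*is almost surely finite, and it is even with probability $1/2$. The laws of $Y$ conditioned on $\mathcal N$ being even and on $\mathcal N$ being odd are mutually singular. Under both, every joint moment $\mathbb E[Y_{u_1}^{k_1}\cdots Y_{u_l}^{k_l}]$ equals that of $Y$.*

Now consider a polynomial diffusion $X$ covered by Theorem 1, with $E$ viable. A *cubature chain* with step $\Delta$ is a Markov chain $(Y^\Delta_t)_{t\in\Delta\mathbb N_0}$ on a finite or countable subset of $E$ such that $\mathbb E_yp(Y^\Delta_\Delta)=\mathbb E_yp(X_\Delta)$ for all states $y$ and all polynomials $p$ of degree at most four. This includes the discrete-time rules of [FLP] of order at least four. By Tchakaloff's theorem [BT], such chains exist for every step and starting point, with finitely many successors per state.

**Corollary 4.** *If $\Delta\to0$ and $Y_0^\Delta=y_\Delta\to x$, then the linearly interpolated chains converge in law to $X$ started at $x$. For every bounded continuous payoff $\Phi$,*
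$$\sup_{\tau\le T}\mathbb E\,\Phi(\tau,Y^\Delta_\tau)\longrightarrow\sup_{\tau\le T}\mathbb E_x\Phi(\tau,X_\tau),$$
*where the suprema are over stopping times, with values in $\Delta\mathbb N_0$ on the left.*

We do not prove uniqueness on arbitrary closed state spaces. For example, cones of positive semidefinite matrices are not covered. We make no claim about pathwise uniqueness.

### Method

We observe two solutions through a noisy channel and estimate how fast the information distinguishing them can grow. The estimate is a commutator argument in the spirit of DiPerna–Lions [DL] and Le Bris–Lions [LL]. It is applied to a ratio of solutions of the forward equation, a device also used in [BKRS].

Our channel is the Poisson–gamma transition kernel of a squared Bessel process of very small dimension. Poisson representations of such kernels also underlie [DP, BP2]. Here the kernel serves as a mollifier. It almost commutes with $x\partial_x^2$, and it turns every inward drift into jumps at a nonnegative rate. This removes the need for lower bounds on the coefficients. One logarithmic loss remains, and we remove it by choosing the mollification scale.

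## 2. The kernel

Fix $0<\beta\le\frac12$. Given $x=r^2\ge0$, let $N$ be Poisson with mean $x$. Given $N$, let $S^2$ be gamma distributed with shape $N+\beta$ and scale one. The density of $S>0$ is
$$\phi(x,s)=2s^{2\beta-1}e^{-x-s^2}h(xs^2),\qquad h(w)=\sum_{n\ge0}\frac{w^n}{n!\,\Gamma(n+\beta)}.$$
Put $w=xs^2$ and $m(w)=wh'(w)/h(w)=\mathbb E[N\mid S=s]$. Define
$$D=\tfrac12\partial_s,\qquad \zeta=s-r,\qquad\varepsilon=m-rs,\qquad\gamma=\frac{1/2-\beta}{s},$$
$$P=\zeta+\frac\varepsilon r,\qquad J=\zeta-\frac\varepsilon s,\qquad Q=J+\gamma,\qquad\theta=1+\frac{\varepsilon}{rs},\qquad H=\zeta^2-2\varepsilon-\beta .$$
Equivalently,
$$P=r\big(s^2h'/h-1\big),\qquad J=s\big(1-xh'/h\big),\qquad\theta=rs\,h'/h. \tag{2}$$
For fixed $\beta$, the function $h'/h$ and all its derivatives are bounded on $\mathbb R_+$. So these three functions are smooth in $(r,s)\in\mathbb R^2$, with $P$ even and $J,\theta$ odd in $s$.

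Finally, let $S^+=\sqrt{S^2+\xi}$, where $\xi$ is an independent standard exponential variable. Let $\psi(x)=\min(x,1/x)$, with $\psi(0)=0$.

**Lemma 5.** *The following hold, with constants independent of $\beta,r,s$.*

(i) $\ r\partial_x\phi=P\phi=-D(\theta\phi)$, $\quad(x\partial_x^2+\beta\partial_x)\phi=H\phi=-D(J\phi)$, $\quad-D\phi=Q\phi$.

(ii) $\ |\varepsilon|\le C$, *and for $r>0$,*
$$DP=\tfrac12+O\big(\tfrac1{rs}\big),\qquad DQ=\tfrac12+O(s^{-2}),\qquad \frac{x\partial_x^2\phi}{\phi}=P^2-\tfrac12-\frac P{2r}+O(r^{-2}).$$

(iii) $\ \int F\,\partial_x\phi\,ds=\mathbb E[F(S^+)-F(S)]$ *for bounded measurable $F$.*

(iv) *At $s=S$ we have $\mathbb E|\zeta|^p\le C_p$ for all $p\geq 1$, $\mathbb EP^2\le1$, and*
$$\mathbb E\big[(1+|\zeta|)^2\varepsilon^2/S^2\big]\le C\log(1/\beta)\,\psi(x).$$

*Proof.* The series gives $wh''+\beta h'=h$, and hence
$$wm'=w+(1-\beta)m-m^2. \tag{3}$$
Differentiating $\phi$ gives the formulas for $P\phi$, $H\phi$ and $Q\phi$. Using $Dm=wm'/s$ and (3), we get $\theta Q-D\theta=P$ and $JQ-DJ=H$. This proves (i).

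Since $wm'=\operatorname{Var}(N\mid S=s)\ge0$, equation (3) gives $m\le1+\sqrt w$. The series also gives $m\le w/\beta$. In terms of modified Bessel functions, $m=\sqrt w\,I_\beta(2\sqrt w)/I_{\beta-1}(2\sqrt w)$. We use the classical expansion
$$I_\nu(z)=\frac{e^z}{\sqrt{2\pi z}}\Big(1-\frac{4\nu^2-1}{8z}+O(z^{-2})\Big),\qquad z\to+\infty,$$
which is uniform for bounded $\nu$ [W, §7.23]. It gives $\varepsilon=\frac14-\frac\beta2+O(w^{-1/2})$ as $w\to\infty$. By (3),
$$w\varepsilon'=\sqrt w\,(\tfrac12-\beta-2\varepsilon)+(1-\beta)\varepsilon-\varepsilon^2 .$$
So $\varepsilon$ and $w\varepsilon'$ are uniformly bounded. Part (ii) follows by differentiation, using $r\partial_x=\frac12\partial_r$ and $x\partial_x^2=(r\partial_x)^2-\frac12\partial_x$.

Part (iii) is the Poisson identity $\partial_x\mathbb EG(N)=\mathbb E[G(N+1)-G(N)]$.

For (iv), the $n$th cumulant of $S^2$ is $n!\,x+(n-1)!\,\beta$. Thus $\mathbb E|S^2-x|^p\le C_p(1+x)^{p/2}$, which bounds the moments of $\zeta$. Next, $rP=\mathbb E[N-x\mid S]$ gives $\mathbb EP^2\le1$. For the last bound we use
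$$\mathbb E[m\,G(S)]=\mathbb E[N\,G(S)]=x\,\mathbb EG(S^+),\qquad \varepsilon^2/S^2\le2m^2/S^2+2x. \tag{4}$$

On $\{S\le1\}$ we have $|\zeta|\le1+r$. This event has probability at most $e\,\mathbb Ee^{-S^2}\le Ce^{-x/2}$. The density of $(S^+)^2$ on $(0,1]$ is at most $2e^{-x}\sum_n x^n/n!^2\le Ce^{-x/2}$. Hence (4) gives
$$\mathbb E[m^2/S^2;S\le1]\le Cxe^{-x/2}\int_0^1\min\Big(\frac{xz}\beta,1+r\Big)\frac{dz}z\le Cx(1+x)e^{-x/2}\log\frac1\beta .$$
So this event contributes at most $C\log(1/\beta)\psi(x)$.

On $\{S>1\}$ there are two cases. If $x\ge1$, use $|\varepsilon|/S\le C(1+|\zeta|)/r$. If $x\le1$, then $m\le2S$, so $m^2/S^2\le2m$, and we apply (4). In both cases the contribution is at most $C\psi(x)$. ∎

## 3. Uniqueness for the forward equation

With $r=\sqrt x$ and $\partial_j=\partial/\partial x_j$, the generator in Theorem 2 is
$$L=\sum_{i,j,k}\sigma_{ik}(r)\sigma_{jk}(r)\,r_ir_j\,\partial_i\partial_j+\sum_j\big(\lambda_j(r)^2+r_jg_j(r)\big)\partial_j .$$

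**Proposition 6.** *Let $\sigma,\lambda,g$ be bounded and Lipschitz and satisfy (1). Let $\mu_t^\pm$, $0\le t\le T$, be weakly continuous families of probability measures on a fixed compact subset of $\mathbb R_+^d$. Suppose that $\frac d{dt}\mu^\pm_t(F)=\mu^\pm_t(LF)$ for all smooth $F$. If $\mu_0^+=\mu_0^-$, then $\mu_t^+=\mu_t^-$ for all $t$.*

The proof has five steps.

### Step 1. Rescaling and notation

Fix $0<\delta\le\frac12$ and set $\beta=\delta^2$. Replace the state $x$ by $x/\delta$. Each coefficient $F\in\{\sigma,\lambda,g\}$ becomes $\delta^{-1/2}F(\delta^{1/2}\,\cdot)$. Lipschitz constants are unchanged, and sup norms are $O(\delta^{-1/2})$. We use these variables until Step 5. Constants $C$ and $O(\cdot)$ are independent of $\delta$ and $t$.

Now let $\phi(x,s)=\prod_j\phi(x_j,s_j)$. A subscript $j$ on an object from Section 2 refers to the $j$th coordinate. Put
$$Z=1+|s-r|,\qquad \Omega=Z^4+Z\sum_j|P_j|+\sum_k\frac{\varepsilon_k^2}{s_k^2}\Big(Z^2+\sum_{j\ne k}P_j^2\Big).$$
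We prove pointwise estimates when all $r_j>0$. They extend to the boundary by continuity, using (2).

Extend $\sigma_{jk}$ to $\mathbb R^d$ so that in each variable it has the parity of the monomial $r_jr_k$. By (1), the extension is Lipschitz. For Lipschitz $F$, let $\hat F$ be its convolution with a fixed smooth, compactly supported probability density that is even in each variable. Then $\hat F$ has the parities of $F$, and its derivatives of each positive order are bounded.

**Coefficients without hats are evaluated at $r$, and coefficients with hats at $s$.** Thus $|F-\hat F|\le CZ$. By oddness, for $j\ne k$,
$$|\sigma_{jk}|\le C\min(r_j,r_k),\qquad|\hat\sigma_{jk}|\le C\min(s_j,s_k,s_js_k),\qquad|D_j\hat\sigma_{jk}|\le Cs_k. \tag{5}$$
If $F$ is odd in the $j$th variable, then
$$FP_j-(\hat FQ_j-D_j\hat F)=(F-\hat F)\zeta_j+F\frac{\varepsilon_j}{r_j}+\hat F\Big(\frac{\varepsilon_j}{s_j}-\gamma_j\Big)+D_j\hat F=O(Z^2). \tag{6}$$

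Lemma 5(i), (ii) and (5) give
$$\frac{L\phi}\phi=\sum_k\ell_k+\sum_jG_jP_j+\sum_j(\lambda_j^2-\beta\sigma_{jj}^2)\frac{\partial_j\phi}\phi+O(1), \tag{7}$$
where
$$\ell_k=\sigma_{kk}^2H_k+2\sigma_{kk}P_ky_k+y_k^2-\tfrac12\sum_{j\ne k}\sigma_{jk}^2,\qquad y_k=\sum_{j\ne k}\sigma_{jk}P_j,\qquad G_j=g_j-\sum_{k\ne j}\frac{\sigma_{jk}^2}{2r_j}.$$
By (1) and (5), $G_j$ is Lipschitz uniformly in $\delta$ and vanishes at $r_j=0$. We extend it with the parities of $r_j$.

### Step 2. The information functional

Write $\mu_t=\frac12(\mu_t^++\mu_t^-)$ and $\frac12(\mu_t^+-\mu_t^-)=\rho_t\mu_t$, where $|\rho_t|\le1$. For fixed $t$, let $(X,S)$ have law $\mu_t(dx)\phi(x,s)\,ds$, and set
$$f(s)=\mathbb E[\rho_t(X)\mid S=s],\qquad R(x,s)=\rho_t(x)-f(s),\qquad I(t)=\mathbb Ef(S)^2 .$$
Then $|R|\le2$, $\mathbb E[R\mid S]=0$, $I(0)=0$, and
$$I(t)=\mu_t(\rho_t^2)-\mathbb ER^2. \tag{8}$$

Write $\langle F\rangle=\iint R^2F\,ds\,\mu_t(dx)$. Differentiating $I(t)=\int\mu_t(\rho_t\phi)^2/\mu_t(\phi)\,ds$ gives
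$$I'(t)=\iint(2\rho_tf-f^2)\,L\phi\,ds\,\mu_t(dx)=-\langle L\phi\rangle, \tag{9}$$
because $\int L\phi\,ds=0$. The differentiation is justified by the bound $|L\phi|\le C_\delta(1+|s|)^4\phi$ on the compact support. We need a lower bound for $\langle L\phi\rangle$.

For a vector field $B=\sum B_j(x,s)D_j$, write $B^*F=-\sum D_j(B_jF)$. Call $B$ *admissible* if each $B_j/s_j$ is smooth in $s\in\mathbb R^d$, and it and its first derivatives grow at most polynomially, locally uniformly in $x$. For such $B$ we may integrate by parts. Indeed, the boundary terms at $s_j=0$ are $O(s_j^{2\beta})$, and $|D_jf|\le C_\delta s_j$ because $h'/h$ is bounded. We obtain
$$\langle B^*\phi\rangle=-2\,\mathbb E[R\,Bf],\qquad\text{which is zero if $B$ does not depend on $x$.} \tag{10}$$

### Step 3. First-order terms

Apply (6) to $G_j$, and (10) to the field $\hat G_jD_j$. This gives
$$|\langle G_jP_j\phi\rangle|\le C\,\mathbb E[R^2Z^2]. \tag{11}$$
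By Lemma 5(iii),
$$|\langle\beta\sigma_{jj}^2\partial_j\phi\rangle|\le C\beta/\delta=C\delta. \tag{12}$$

For the inward drift, let $\Delta f$ be the change in $f(S)$ when $S_j$ is replaced by $S_j^+$. By Lemma 5(iii),
$$\langle\lambda_j^2\partial_j\phi\rangle=\mathbb E\big[\lambda_j(r)^2\big((\Delta f)^2-2R\,\Delta f\big)\big].$$
We may add $2\mathbb E[\lambda_j(S)^2R\,\Delta f]$, which is zero. With $\eta=\lambda_j(r)-\lambda_j(S)$, the integrand becomes
$$\lambda_j(r)^2(\Delta f)^2-4\lambda_j(r)\eta R\,\Delta f+2\eta^2R\,\Delta f\ \ge\ -4\eta^2R^2-4\eta^2|R| .$$
Since $|\eta|\le CZ$,
$$\langle\lambda_j^2\partial_j\phi\rangle\ge-C\,\mathbb E[|R|Z^2]. \tag{13}$$

### Step 4. Second-order terms

We show that
$$\langle\ell_k\phi\rangle\ge-C\,\mathbb E[R^2\Omega]. \tag{14}$$
Fix $k$. Omit the subscript $k$ from $D,P,J,Q,H,\theta,\gamma,\varepsilon,y,\ell$, and let sums run over $j\ne k$. Write $\alpha=\sigma_{kk}$, $\tau_j=\sigma_{jk}$ and $\kappa=\alpha-\hat\alpha$. Define
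$$U=\sum\hat\tau_jD_j,\qquad V=\hat\alpha D+U,\qquad B=(V\hat\alpha)D+\sum(V\hat\tau_j)D_j-\gamma\hat\alpha U,$$
$$\hat y=\frac{U^*\phi}\phi=\sum(\hat\tau_jQ_j-D_j\hat\tau_j),\qquad\omega=D\hat\alpha-\hat y,$$
$$q=\hat\alpha J-\omega,\qquad c=\kappa J+\theta y+\omega,\qquad u=q+2c=(2\alpha-\hat\alpha)J+2\theta y+\omega .$$
(The function $\hat y$ is defined by this formula and is not a convolution.) By (2) and the parities of $\hat\sigma$, the function $u$ is smooth in $s$ and odd in $s_k$, and the fields $uV$ and $B$ are admissible. The field $B$ does not depend on $x$, so $\langle B^*\phi\rangle=0$.

*The dissipative part.* The function $q$ differs from $-V\phi/\phi$ by a function of $s$ alone. Applying $V$ to the identity $\int R\phi\,\mu_t(dx)=0$ therefore gives $\mathbb E[Rq\mid S]=-Vf$. By (10),
$$\langle V^*(u\phi)\rangle=2\,\mathbb E(Vf)^2-4\,\mathbb E[cR\,Vf]\ge-2\,\mathbb E[c^2R^2].$$
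So (14) follows once we prove
$$c^2+|c_0|\le C\Omega,\qquad\text{where}\quad c_0=\ell-\frac{V^*(u\phi)-B^*\phi}{\phi}. \tag{15}$$

*Computation of $c_0$.* Note that $Dy=UJ=U\theta=0$ and $\hat\alpha(2\alpha-\hat\alpha)=\alpha^2-\kappa^2$. By Lemma 5(i), the two parts of $V^*(u\phi)/\phi$ are
$$-\frac{D(\hat\alpha u\phi)}\phi=(\alpha^2-\kappa^2)H-2(\kappa J+\theta y)D\hat\alpha+2\hat\alpha yP+\hat\alpha\omega Q-D(\hat\alpha\omega),$$
$$\frac{U^*(u\phi)}\phi=u\hat y+JU\hat\alpha-2\theta Uy-U\omega .$$
Adding them and using $Q=J+\gamma$ gives
$$\begin{aligned}\frac{V^*(u\phi)}\phi={}&(\alpha^2-\kappa^2)H-2cD\hat\alpha+2\hat\alpha yP+2\kappa J\hat y-\hat y^2+2\theta(y\hat y-Uy)\\&+\big[QV\hat\alpha-\gamma\hat\alpha\hat y-V\omega\big]+(D\hat\alpha)^2-\gamma U\hat\alpha .\end{aligned}$$
The last two terms are $O(1)$ by (5). Put $\operatorname{div}V=D\hat\alpha+\sum D_j\hat\tau_j$. Then
$$-V\omega=\sum Q_jV\hat\tau_j+\sum\hat\tau_j^2D_jQ_j-V(\operatorname{div}V),$$
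$$\frac{B^*\phi}\phi=QV\hat\alpha+\sum Q_jV\hat\tau_j-V(\operatorname{div}V)-\gamma\hat\alpha\hat y+O(1).$$
Here the $O(1)$ consists of $\gamma U\hat\alpha$ and products of two first derivatives of $\hat\sigma$. By Lemma 5(ii) and (5), the square bracket above equals $B^*\phi/\phi+\frac12|\hat\tau|^2+O(1)$, and
$$Uy=\sum\tau_j\hat\tau_jD_jP_j=\tfrac12\,\tau\cdot\hat\tau+O(\min(1,s_k)). \tag{16}$$
Subtracting from $\ell=\alpha^2H+2\alpha Py+y^2-\frac12|\tau|^2$, we find
$$c_0=\kappa^2H+2cD\hat\alpha+2\kappa(yP-\hat yJ)+(y-\hat y)^2-\tfrac12|\tau-\hat\tau|^2-2(\theta-1)(y\hat y-Uy)+O(1). \tag{17}$$

*Estimates.* Put $\Pi=\sum_{j\ne k}|P_j|$. By Step 1, Lemma 5(ii) and (16),
$$|\kappa|+|\tau-\hat\tau|\le CZ,\qquad|H|+|y-\hat y|\le CZ^2,$$
$$|y|\le Cr_k\Pi,\qquad|\hat y|\le Cs_kZ,\qquad|Uy|\le Cs_k(1+r_k).$$
Recall that $\theta-1=\varepsilon/(r_ks_k)$ and $\varepsilon/r_k=P-\zeta_k$. It follows that
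$$|c|=|\kappa J+D\hat\alpha+(y-\hat y)+(\theta-1)y|\le CZ^2+C\frac{|\varepsilon|}{s_k}(Z+\Pi),$$
$$|yP-\hat yJ|=\Big|\zeta_k(y-\hat y)+\varepsilon\frac y{r_k}+\varepsilon\frac{\hat y}{s_k}\Big|\le C(Z^3+\Pi),$$
$$|(\theta-1)(y\hat y-Uy)|\le C(Z\Pi+Z+|P|).$$
With (17), these bounds prove (15), and hence (14).

### Step 5. Choice of scale

Combining (7), (9) and (11)–(14) gives
$$I'(t)\le C\,\mathbb E[|R|\,\Omega]+C\delta .$$
By Lemma 5(iv), the first two terms of $\Omega$ are bounded in $L^{3/2}$, while $\|R\|_3\le C(\mathbb ER^2)^{1/3}$. For the last term of $\Omega$, use $|R|\le2$, Lemma 5(iv), and the independence of the $S_j$ given $X$. From now on $\mu_t$ and $\rho_t$ refer to the original, unscaled variables. We obtain
$$\sup_{t\le T}I(t)\le C\int_0^T(\mathbb ER^2)^{1/3}dt+C\log\frac1\delta\int_0^T\!\!\int\sum_k\psi\Big(\frac{x_k}\delta\Big)\mu_t(dx)\,dt+CT\delta. \tag{18}$$

For each $t$, we claim that $\mathbb ER^2\to0$ as $\delta\to0$. Conditional expectation minimizes mean square error. Also $(\delta S_j^2)_j$ converges in probability to the unscaled state, by Lemma 5(iv). Hence $\limsup\mathbb ER^2\le\mu_t((\rho_t-F)^2)$ for every bounded continuous $F$. Such $F$ are dense in $L^2(\mu_t)$, which proves the claim. By dominated convergence, the first term of (18) tends to zero.

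Let $o_n$ be the double integral in (18) for $\delta=2^{-n}$. Since $\sup_{x\ge0}\sum_n\psi(2^nx)<\infty$, we have $\sum_no_n<\infty$. Therefore $\liminf_n no_n=0$, and the right side of (18) tends to zero along a subsequence. By (8), $\mu_t(\rho_t^2)=0$ for every $t$. This proves Proposition 6. ∎

## 4. Proofs of Theorems 1 and 2

### 4.1. Localization

**Lemma 7.** *Suppose each point of $E$ has a neighbourhood $O$ with the following property. For every $\chi\in C_c^\infty(O)$ with $0\le\chi\le1$, the one-dimensional marginals of $(E\cap\operatorname{supp}\chi)$-valued solutions for $\chi^2\mathcal G$ are determined by the initial law. Then uniqueness in law holds for $\mathcal G$.*

*Proof.* By [EK, Theorem 4.4.2], uniqueness of marginals for all initial laws gives uniqueness in law for $\chi^2\mathcal G$. Choose $\chi=1$ on a ball $O'$ around the given point. Take a solution $X$ for $\mathcal G$ that starts in $O'$. Time-change it by the inverse of $\int\chi^{-2}(X_t)\,dt$, and stop it when it reaches $\{\chi=0\}$. The result is a solution for $\chi^2\mathcal G$ that agrees with $X$ until it leaves $O'$. So the law of $X$ up to that exit is unique.

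Choose a locally finite family of such balls whose concentric half-size balls cover $E$. At each stage, run the process until it leaves the first ball whose half-size ball contains the current point. By regular conditioning, the law is determined up to each of these successive exit times, as in [SV, §6.6]. The times tend to infinity by continuity of paths. ∎

*Proof of Theorem 2.* The operator $\chi^2L$ has coefficients $\chi\sigma$, $\chi\lambda$, $\chi^2g$. These are bounded and Lipschitz in $r$, and they satisfy (1). Apply Proposition 6 and Lemma 7. ∎

### 4.2. Local structure of the state space

Write $\Gamma(p,p')=\frac12\nabla p^\top a\nabla p'$.

**Lemma 8.** *In each case of Theorem 1, every $x_0\in E$ has a neighbourhood $O$ on which there are a smooth submanifold $M$ and smooth functions $p_1,\dots,p_l$ vanishing at $x_0$, with $l\ge0$, such that:*

(R1) *$E\cap O=\{x\in M\cap O:p_j(x)\ge0\ \forall j\}$, and some $v\in T_{x_0}M$ satisfies $\nabla p_j(x_0)\cdot v>0$ for all $j$;*

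(R2) *on $E\cap O$, we have $a\nabla p_j=p_jh_j$ and $\Gamma(p_i,p_j)=p_ip_jc_{ij}$ for $i\ne j$, with $h_j,c_{ij}\in C^2(O)$;*

(R3) *$\mathcal Gp_j\ge-Cp_j$ on $E\cap O$.*

*Proof.* Suppose first that $E$ is viable, that $p\ge0$ on $E$ near $x\in E$, and that $p(x)=0$. For every $K$, the function $p-Kp^2$ has a local minimum on $E$ at $x$. The maximum principle gives $\mathcal Gp(x)\ge2K\Gamma(p,p)(x)$. Hence
$$\mathcal Gp(x)\ge0,\qquad a\nabla p(x)=0. \tag{19}$$

*Case (c).* Take the corner coordinates as the $p_j$. Then (R1) is clear. By (19), the $C^4$ function $a\nabla p_j$ vanishes on the $j$th face, and $\Gamma(p_i,p_j)$ vanishes on both the $i$th and the $j$th face. Taylor's formula with integral remainder gives (R2). Condition (R3) follows from (19), since $\mathcal Gp_j$ is locally Lipschitz.

*Case (b).* Let $M$ be the affine hull of $E$, and let the $p_j$ be affine functions defining the facets through $x_0$. Any $v$ pointing into the relative interior gives (R1). By (19), the polynomial $a\nabla p_j$ vanishes on the $j$th facet, so it is divisible by $p_j$ on $M$. The $p_j$ are pairwise coprime on $M$, which gives (R2). By Hoffman's bound [H], the distance from $x\in E$ to the $j$th facet is at most $Cp_j(x)$. With (19), this gives (R3).

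*Case (a).* Consider the $p\in\mathcal P$ that vanish at $x_0$. Suppose no $v$ as in (R1) exists. By Gordan's alternative, there is a combination $F=\sum c_pp+\sum c_qq$ with $\nabla F(x_0)=0$, where the $c_p$ are nonnegative and not all zero. By hypothesis, $\mathcal GF(x_0)>0$.

On $M$ we have $a\nabla F=\sum c_pp\,h_p$. Every vector in the range of $a(x_0)$ is tangent to $M$ and orthogonal to each $\nabla p(x_0)$. Differentiating along such vectors gives $a\,\nabla^2F\,a=0$ at $x_0$. Hence $\mathcal GF(x_0)=\frac12\operatorname{tr}(a\nabla^2F)(x_0)=0$, a contradiction. So (R1) holds.

In particular, each such $p$ has nonzero differential on $M$ at $x_0$. It is therefore prime in the ring of analytic germs on $M$ at $x_0$. If two of them differ by a unit, the unit is positive by (R1), and we discard one of the two. For those that remain, $\Gamma(p_i,p_j)$ is divisible by both primes, hence by their product. This gives (R2). Condition (R3) holds because $\mathcal Gp_j(x_0)>0$. ∎

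### 4.3. A Lipschitz square root

We need a two-point version of the Phillips–Sarason argument [PS].

**Lemma 9.** *Let $A,A'$ be positive semidefinite $n\times n$ matrices and let $\eta>0$. If $(1-t)A+tA'+\eta^2(1+t^2)I\succeq0$ for all $t\in\mathbb R$, then $\|A^{1/2}-A'^{1/2}\|\le C_n\eta$.*

*Proof.* Put $\Delta=A'-A$ and $S_\tau=(A+\tau\Delta+3\eta^2I)^{1/2}$ for $0\le\tau\le1$. The hypothesis gives $S_\tau^2+t\Delta+2\eta^2t^2I\succeq0$ for all $t$. Hence $|u^\top\Delta u|\le3\eta|u||S_\tau u|$ for all $u$.

Let $u_i$ be orthonormal eigenvectors of $S_\tau$, with eigenvalues $s_i$. Polarization gives $|u_i^\top\Delta u_j|\le C\eta(s_i+s_j)$. In this basis, $dS_\tau/d\tau$ has entries $u_i^\top\Delta u_j/(s_i+s_j)$. So $\|S_1-S_0\|\le C_n\eta$. Finally, $S_0$ and $S_1$ are within $\sqrt3\,\eta$ of $A^{1/2}$ and $A'^{1/2}$. ∎

### 4.4. Proof of Theorem 1

Fix $x_0$ and take the data of Lemma 8. We shrink $O$ as needed. Put $n=l+d$, and add the functions $p_{l+i}(x)=1+x_i-x_{0,i}$, which are bounded away from zero on $O$. By (R2) and (R3), on $E\cap O$ and for all $i,j\le n$,
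$$\Gamma(p_i,p_i)=p_i\kappa_i,\qquad\Gamma(p_i,p_j)=p_ip_jc_{ij}\quad(i\ne j),\qquad \Lambda_i:=\mathcal Gp_i+C_0p_i\ge0 .$$
Here $C_0$ is a constant and $\kappa_i,c_{ij},\Lambda_i$ are $C^2$.

Define a symmetric matrix $A(x,r)$ by
$$A_{ii}=\kappa_i(x),\qquad A_{ij}=r_ir_jc_{ij}(x)\quad(i\ne j).$$
The variables $r_1,\dots,r_l$ are free. For $j>l$ we always set $r_j=\sqrt{p_j(x)}$, a smooth function of $x$. We claim that, for $x$ near $x_0$,
$$A(x,r)\succeq0\quad\text{if }x\in E\text{ and }r_j^2\le p_j(x)\text{ for all }j\le l. \tag{20}$$
If $r=\sqrt{p(x)}$, then $(r_ir_jA_{ij})=(\Gamma(p_i,p_j))\succeq0$. This gives $A\succeq0$ when all $p_j(x)>0$, and such points are dense by (R1). Changing the sign of $r_j$ conjugates $A$ by a coordinate reflection. Since $A$ is affine in each $r_j$, (20) follows.

Now take $x,x'\in E$ near $x_0$, and take $r,r'$ with $r_j^2=p_j(x)$ and $r_j'^2=p_j(x')$. The signs are arbitrary for $j\le l$. Put $\eta=|r-r'|$, so that $|x-x'|\le C\eta$. We show that
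$$\|A(x,r)^{1/2}-A(x',r')^{1/2}\|+\sum_i\big|\sqrt{\Lambda_i(x)}-\sqrt{\Lambda_i(x')}\big|\le C\eta. \tag{21}$$
We may assume $\eta>0$. In a chart of $M$, set
$$x(t)=(1-t)x+tx'+K\eta^2(1+t^2)v,\qquad r_j(t)=(1-t)r_j+tr_j'\quad(j\le l).$$
By Taylor's formula and (R1),
$$p_j(x(t))-r_j(t)^2\ge(c_1K-C)\,\eta^2(1+t^2),\qquad c_1>0,$$
as long as the points involved stay in a fixed small ball of the chart. First fix $K$ large. Then choose $c_2>0$ and the neighbourhood of $x_0$ so small that this applies whenever $|t|\le c_2/\eta$. For these $t$, (20) gives
$$0\preceq A(x(t),r(t))=(1-t)A(x,r)+tA(x',r')+O(\eta^2(1+t^2)).$$
For $|t|>c_2/\eta$ we have $|t|\,\|A(x',r')-A(x,r)\|\le C\eta^2t^2$. So Lemma 9 applies, with $C\eta$ in place of $\eta$. The same argument applies to each scalar $\Lambda_i$. This proves (21).

Since $r=\sqrt{p(x)}$ determines $x$ in a Lipschitz way, we may define
$$\sigma(r)=A(x,r)^{1/2},\qquad\lambda_i(r)=\sqrt{\Lambda_i(x)},\qquad g_i(r)=-C_0r_i .$$
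These functions are Lipschitz by (21). Next apply (21) with $x'=x$ and with $r'$ obtained from $r$ by changing the sign of $r_i$, where $i\le l$. This changes the sign of $\sigma_{ij}$ for $j\ne i$. Hence
$$|\sigma_{ij}|=|\sigma_{ji}|\le Cr_i\qquad(j\ne i).$$
For $i>l$ this bound is trivial.

Let $X$ be a solution for $\chi^2\mathcal G$ as in Lemma 7. By Itô's formula, $p(X)$ solves the martingale problem for $L$ with coefficients $\chi\sigma$, $\chi\lambda$, $\chi^2g$. Extend these from the compact set $\sqrt p\,(E\cap\operatorname{supp}\chi)$ to bounded Lipschitz functions on $\mathbb R^n_+$. Then truncate the off-diagonal entries at $\pm C\min(r_i,r_j)$ and the $g_i$ at $\pm Cr_i$. This leaves the original values unchanged and ensures (1).

Proposition 6 now determines the marginals of $p(X)$, and hence those of $X$. Lemma 7 completes the proof. ∎

## 5. Proof of Theorem 3

Put $I_n=(t_{n+1},t_n]$, and let $\xi_n$ be the increment of $W$ over $I_n$. Since $n\sqrt{|I_n|}\asymp n^{1/4}$, the probabilities $\mathbb P(\xi_n>n|I_n|)$ are summable. So $\mathcal N<\infty$ almost surely.

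A monomial $F=\prod_i Y_{u_i}^{k_i}$ is a constant multiple of $\exp(\int k\,dW)$, where $k=\sum_i k_i\mathbf 1_{(0,u_i]}$. On $(0,\infty)$, the function $k$ is bounded and nonincreasing, with nonnegative integer values.

We claim that **$k\equiv n$ on $I_n$ for some $n$.** Let $n$ be the least index such that $k\le n$ throughout $I_n$. If $n=0$, we are done. Otherwise $k\ge n$ at some point of $I_{n-1}$. The interval $I_n$ lies to the left of that point, so $k\ge n$ on $I_n$. This proves the claim.

Let $d\widetilde{\mathbb P}=F\,d\mathbb P/\mathbb EF$. By the Cameron–Martin theorem, under $\widetilde{\mathbb P}$ the $\xi_j$ are independent Gaussian variables with means $\int_{I_j}k$. For the index $n$ just found, the event $\{\xi_n>n|I_n|\}$ has probability exactly $1/2$ and is independent of the other increments. Therefore
$$\mathbb E[(-1)^{\mathcal N}F]=0\qquad\text{for every monomial }F .$$
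Taking $F=1$ shows that each parity has probability $1/2$. The two conditional laws have densities $1\pm(-1)^{\mathcal N}$, so both have the joint moments of $Y$. They are mutually singular because $\mathcal N$ is a function of the path of $Y$. ∎

## 6. Proof of Corollary 4

Given Theorem 1, the argument is standard. The moment formula [FL, Theorem 3.1] states that $\mathbb E_xp(X_t)=e^{t\mathcal G}p(x)$ for polynomials $p$. By iteration, $\mathbb E_yp(Y^\Delta_t)=e^{t\mathcal G}p(y)$ at grid times whenever $\deg p\le4$.

For $p=|\cdot-y|^4$ we have $p(y)=\mathcal Gp(y)=0$. Hence $\mathbb E_y|Y^\Delta_t-y|^4\le C_T(1+|y|^4)t^2$ for $t\le T$. The Markov property gives $\mathbb E|Y^\Delta_t-Y^\Delta_s|^4\le C|t-s|^2$, so the interpolated chains are tight.

For $\deg p\le2$, the process
$$p(Y^\Delta_t)-\sum_{s\in\Delta\mathbb N_0,\ s<t}(e^{\Delta\mathcal G}-1)p(Y^\Delta_s)$$
is a martingale, bounded in $L^2$ on $[0,T]$ uniformly in $\Delta$. So every limit point is a continuous $E$-valued semimartingale with drift $b$ and covariation density $a$. By Theorem 1 it has the law of $X$.

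For the stopping problems, restrict exercise to the dates $jT/k$, $0\le j\le k$, rounded down to the grid for the chains. Any stopping time can be postponed to the next such date. By tightness, the resulting loss in value tends to zero as $k\to\infty$, uniformly in the limit $\Delta\to0$. The same holds for $X$.

For fixed $k$, the values converge by backward induction. Indeed, suppose uniformly bounded functions $u_\Delta$ satisfy $u_\Delta(z_\Delta)\to u(z)$ whenever states $z_\Delta$ converge to $z$. If grid times $t_\Delta$ converge to $t$, then convergence in law and Skorokhod's representation give $\mathbb E_{z_\Delta}u_\Delta(Y^\Delta_{t_\Delta})\to\mathbb E_zu(X_t)$. Taking the maximum with the payoff preserves this mode of convergence. ∎
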